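\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\bC}{{\bf C}}
\newcommand{\bZ}{{\bf Z}}
\newcommand{\bQ}{{\bf Q}}
\newcommand{\bF}{{\bf F}}
\newcommand{\Kb}{{\overline K}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cL}{{\cal L}}
\newcommand{\ord}{{\rm ord}}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}
\title{On the Frey--Mazur conjecture for semistable elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For two non-isogenous elliptic curves whose $\ell$-torsion Galois modules are isomorphic, we bound the prime $\ell$ in terms of a Szpiro ratio, with no other dependence on the heights. We deduce the Frey--Mazur conjecture for non-isotrivial semistable elliptic curves over function fields of any characteristic, with an explicit bound depending only on the genus. Over $\bQ$, we show that the $abc$ conjecture implies the Frey--Mazur conjecture for semistable curves, and that the latter holds unconditionally on a set of curves of density one. The main step is a period inequality which uses the Tate uniformizations at many places at once.
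\end{abstract}

AMS classification: 11G05 (primary), 11G07 and 11J89 (secondary)
\parindent=0cm
\parskip=.2cm

\section*{Introduction}

Let $E$ and $E'$ be elliptic curves over a number field $K$, and let $\ell$ be a prime number. By Faltings' theorem, they are isogenous if their $\ell$-adic Tate modules are isomorphic. Mazur [Ma] asked what can be said if we only have an isomorphism of Galois modules
$$\psi:\,E[\ell]\to E'[\ell].$$
For small $\ell$ the curves need not be isogenous (see for example [KO]). The {\it Frey--Mazur conjecture} predicts that they are as soon as $\ell$ exceeds a constant which depends on $K$, but on neither curve (see [Da], [Fr]). The same question makes sense for non-isotrivial curves over a function field in one variable. Unless we say otherwise, ``isogenous'' will mean isogenous over an algebraic closure.

Over number fields, Masser and W\"ustholz [MW2] bounded $\ell$ by a power of the heights of the two curves, and explicit bounds follow from work of Gaudron and R\'emond [GR]. Frey [Fr] showed that the $abc$ conjecture gives a bound when one of the two curves is fixed. Over complex function fields the conjecture is a theorem of Bakker and Tsimerman [BT], whose bound depends only on the gonality. Their proof estimates volumes of curves in a product of two hyperbolic surfaces, and so applies neither in characteristic $p$ nor over number fields. To our knowledge, the conjecture was open in characteristic $p$ even for semistable curves, and its semistable case over $\bQ$ was not known to follow from $abc$.

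Let $h(E)$ be the height of the $j$-invariant of $E$, and let $f(E)$ be the logarithmic size of the radical of its denominator. We put
$$\sigma(E)=h(E)/f(E).$$
For semistable $E$, this is the ratio that Szpiro's conjecture, in its strong form, asserts to be bounded. Suppose that $\psi$ exists, that $E$ and $E'$ are not isogenous, and that $h(E)\geq h(E')$. Our main result (Theorem \ref{main}) is that over a function field of any characteristic different from $\ell$, we have
$$\ell\leq 40000\,\sigma(E)^3,$$
and that over a number field, $\ell$ is bounded by a polynomial in $\sigma(E)$ and $[K:\bQ]$.

Szpiro's conjecture is a theorem over function fields, and so we obtain the Frey--Mazur conjecture for non-isotrivial semistable curves over a function field of genus $g$, in every characteristic, with the bound $10^7(2g+1)^3$. Over $\bQ$ we obtain it for semistable curves assuming $abc$, and with no assumption for a set of curves of density one. We do not prove the conjecture in general. In particular, the method gives nothing new for curves with integral $j$-invariant.

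The proof begins with an observation of Kraus and Oesterl\'e [KO]: at a place of multiplicative reduction, the valuations of the two Tate periods strongly constrain $\psi$. If $\sigma(E)$ is bounded, then a single multiple of $\psi$ matches the two Tate uniformizations on a set of places which carries a fixed proportion of the height. This way of using a Szpiro ratio to select places goes back to Hindry and Silverman [HS]. We then show that such a set of places can only carry a proportion $O(1/\ell)$ of the height, up to a small error (Theorem \ref{period}).

This last inequality is a non-archimedean relative of the period theorem of [MW1], and it plays the part of the multiplicity estimate at the cusps in [BT]. We prove it with an interpolation determinant in the sense of Laurent [La], formed from theta functions. The theta functions of Tate curves were used in transcendence theory by Bertrand [Be]. What matters here is that {\it one} determinant is small at {\it all} the selected places, so that their contributions add up and the height cancels.

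In \S 1 we collect what we need about Tate curves. We construct the determinant in \S 2 and estimate it in \S 3. The applications are given in \S 4.

\section{Notation and Preliminaries}

\subsection{Notation}

Throughout, $K$ is either a number field, or the function field of a smooth projective curve over an algebraically closed field of any characteristic. We put $\epsilon=1$ in the first case and $\epsilon=0$ in the second. The letters $c,c_0,c_1,\dots$ and $\gamma$ denote positive absolute constants, and $N\geq 2$ is an integer which is invertible in $K$.

For a place $v$ of a number field, $|\cdot|_v$ extends the usual absolute value on $\bQ_v$, and $n_v=[K_v:\bQ_v]/[K:\bQ]$. For a function field, $|x|_v=\exp(-\ord_vx)$ and $n_v=1$. When we pass to a finite separable extension $L/K$, we extend the absolute values and put $n_w=n_v[L_w:K_v]/[L:K]$. The product formula $\sum_v n_v\log|x|_v=0$ holds for $x\neq0$. For $v$ non-archimedean with uniformizer $\pi_v$, we put $f_v=-n_v\log|\pi_v|_v$.

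Let $E/K$ be an elliptic curve with origin $O$ and invariant $j$. For $v$ non-archimedean let $m_v=\max(0,-\ord_vj)$, and let $\Sigma(E)$ be the set of $v$ with $m_v>0$. We define
$$h(E)=\sum_vn_v\log\max(1,|j|_v),\qquad f(E)=\sum_{v\in\Sigma(E)}f_v.$$
Note that $\sum_v m_vf_v\leq h(E)$. If $\Sigma(E)$ is not empty, then $\sigma(E)=h(E)/f(E)$ is defined and is at least $1$. Objects attached to a second curve $E'$ carry a prime, which never denotes a derivative.

\subsection{Tate Curves}

We refer to [Ta] for the following facts. Let $v\in\Sigma(E)$, and choose a place of $\Kb$ above it. There is an element $q\in K_v^*$ with $|q|_v=|j|_v^{-1}$ and a uniformization
$$\Kb_v^*/q^{\bZ}\cong E(\Kb_v).$$
The latter is unique up to sign, and is defined over a separable extension of $K_v$ of degree at most two. If $P\in E[N]$ is the class of $w$, then $w^N=q^k$ for an integer $k$, and $P\mapsto k$ defines a surjection
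$$k_v:\,E[N]\to\bZ/N\bZ.$$
With a suitable sign convention, the Weil pairing of the class of $\zeta\in\mu_N$ with $P$ is $\zeta^{k_v(P)}$.

\begin{definition}
A group isomorphism $\psi:E[N]\to E'[N]$ is {\rm aligned} at $v\in\Sigma(E)\cap\Sigma(E')$ if $k_v'\circ\psi=\pm k_v$ for every choice of a place of $\Kb$ above $v$.
\end{definition}

The next lemma is essentially the computation behind the criterion of [KO] for a congruence to preserve the Weil pairings.

\begin{lemma}\label{align}
Let $\ell\geq5$ be a prime which is invertible in $K$, and let $\psi:E[\ell]\to E'[\ell]$ be an isomorphism of Galois modules. Define $\delta\in\bF_\ell^*$ by $e'(\psi P,\psi Q)=e(P,Q)^\delta$, where $e,e'$ are the Weil pairings. Let $v\in\Sigma(E)$ satisfy $|\ell|_v=1$ and $\ell\nmid m_v$. Then $v\in\Sigma(E')$, and the equation
$$m_v'\,b^2=\delta\, m_v$$
has a solution $b\in\bF_\ell^*$. For any such solution, $b^{-1}\psi$ is aligned at $v$.
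\end{lemma}

{\bf Proof}: Fix a place of $\Kb$ above $v$, and let $\tau$ be an element of its inertia group which multiplies $\pi_v^{1/\ell}$ by a root of unity $\zeta\neq1$. Replacing $\tau$ by its square, we may assume that it fixes all quadratic extensions of $K_v$. Since $\ell$-th roots of units are unramified, $\tau P-P$ is the class of $\zeta^{m_vk_v(P)}$ for $P\in E[\ell]$. Thus $\tau$ has order $\ell$ on $E[\ell]$, and hence on $E'[\ell]$. If $E'$ had potentially good reduction, inertia would act on $E'[\ell]$ through a group of order dividing $24$ (see [ST]). So $v\in\Sigma(E')$.

We now have $e(\tau P-P,P)=\zeta^{m_vk_v(P)^2}$, and the same formula holds on $E'$. As $\psi$ commutes with $\tau$, we get
$$m_v'\,k_v'(\psi P)^2=\delta\,m_v\,k_v(P)^2\qquad\mbox{for all }P\in E[\ell].$$
Therefore $\ell\nmid m_v'$, and $k_v'\circ\psi=bk_v$ for a solution $b$ of our equation. The only other solution is $-b$. $\Box$

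\subsection{Theta Quotients}

Let $F$ be an extension of $K$ over which $E[N]$ is rational, and let $t$ be a formal parameter at $O$ defined over $F$. For $P\in E[N]$ with $P\neq O$, let $g_P$ be the function with divisor $N(P)-N(O)$ such that $t^Ng_P$ has constant term $1$. We define
$$\varphi_P=(t^Ng_P)^{1/N}\in 1+tF[[t]].$$
Roots are always taken by the binomial series. This makes sense because
\begin{equation}\label{binom}
N^{2i}\binom{x}{i}\in\bZ\qquad\mbox{for }x\in\tfrac1N\bZ,\ i\geq0.
\end{equation}
We write $\Delta(t)$ for the discriminant of $E$ with respect to the invariant differential which agrees with $dt$ at $O$. If $t$ is replaced by $\tilde t=\alpha t+\cdots$, then $\Delta(t)$ is multiplied by $\alpha^{-12}$, and every $\varphi_P$ is multiplied by the same series $\tilde t/(\alpha t)$.

For the rest of this subsection, assume that $E[N]$ is rational over $K$ and that $E$ has good or split multiplicative reduction everywhere. We choose a {\it standard parameter} $t_v$ at each place. If the reduction is good, $t_v=-x/y$ on a smooth Weierstrass model. If it is multiplicative, $t_v=u-1$, where $u$ is the multiplicative coordinate of a Tate uniformization. If $v$ is archimedean, we write $E(\bC)=\bC^*/q^{\bZ}$ with $|q|\leq e^{-\pi\sqrt3}$, and again take $t_v=u-1$. In the last two cases $\Delta(t_v)=q\prod_{n\geq1}(1-q^n)^{24}$. Hence $|\Delta(t_v)|_v\max(1,|j|_v)$ is equal to $1$ at every non-archimedean place, and is bounded below by an absolute constant at the others. This gives
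\begin{equation}\label{disc}
\sum_vn_v\log|\Delta(t_v)|_v\geq-h(E)-\epsilon c_1.
\end{equation}

When $t_v=u-1$, we can write down $\varphi_P$ by means of the theta function
$$\Theta(u)=\sum_{n\in\bZ}(-1)^nq^{n(n-1)/2}u^n=(1-u)\Theta_0(u),$$
$$\Theta_0(u)=\prod_{n\geq1}(1-q^n)(1-q^nu)(1-q^nu^{-1}).$$
Let $w$ represent $-P$, and write $w^N=q^{Nr}$ with $r\in\frac1N\bZ$. Since $\Theta(qu)=-u^{-1}\Theta(u)$, the function $u^{Nr}(\Theta(wu)/\Theta(u))^N$ descends to $E$, where its divisor is $N(P)-N(O)$. Thus
\begin{equation}\label{theta}
\varphi_P=u^r\,\frac{\Theta(wu)}{\Theta(w)}\,U,\qquad\mbox{where }U=\frac{\Theta_0(1)}{\Theta_0(u)}.
\end{equation}

\begin{lemma}\label{coeff}
Write $\varphi_P=\sum_i a_it_v^i$ for the series attached to the standard parameter at $v$. Then $|a_i|_v\leq|N|_v^{-3i}$ if $v$ is non-archimedean, and $|a_i|_v\leq cN\,10^i$ if $v$ is archimedean.
\end{lemma}

{\bf Proof}: In the first case the formal group law is integral, so multiplication by $N$ has the form $Nt_v+t_v^2G(t_v)$ with $G$ integral. The disc $|t_v|<|N|_v$ therefore contains no nonzero point of $E[N]$. The function $t_v^Ng_P$ is then invertible on this disc, and so its $i$-th coefficient is at most $|N|_v^{-i}$ in absolute value. We conclude by (\ref{binom}).

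In the second case, choose $w$ with $|r|\leq\frac12$ and let $|t_v|\leq\frac1{10}$. The factors $u^r$, $U$ and $\Theta_0(wu)/\Theta_0(w)$ in (\ref{theta}) are bounded by absolute constants. The remaining factor is
$$\frac{1-wu}{1-w}=1+\frac{t_v}{1-w^{-1}}.$$
Either $w$ is a nontrivial $N$-th root of unity, or $|\log|w||\geq\pi\sqrt3/N$. In both cases $|1-w^{-1}|\geq1/N$. So $|\varphi_P|\leq cN$ on the disc, and we apply Cauchy's inequality. $\Box$

\section{An Interpolation Determinant}

In this section $E$ and $E'$ are not isogenous, their $N$-torsion is rational over $K$, and $\psi:E[N]\to E'[N]$ is any isomorphism of groups. Given formal parameters $t$ and $t'$, we consider the $M=N^2-1$ power series
$$F_P(t,t')=\varphi_P(t)\,\varphi'_{\psi P}(t'),\qquad P\in E[N],\ P\neq O.$$
The following proposition is the only point in \S\S 2 and 3 where we use that the curves are not isogenous. Its proof is the usual way of bounding a Seshadri constant on an abelian surface from below (compare the appendix to [Ba]).

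\begin{proposition}\label{zero}
The $F_P$ are linearly independent over $\Kb$, and a nonzero linear combination of them vanishes at the origin to order at most $2N$.
\end{proposition}

{\bf Proof}: We work over $\Kb$. For $P\in E[N]$, consider on $E\times E'$ the divisor and the line bundle
$$Y_P=\{P\}\times E'+E\times\{\psi P\},\qquad \cL_P=\cO(Y_P-Y_O).$$
The $\cL_P$ form a subgroup of order $N^2$ of ${\rm Pic}^0(E\times E')$. Let $\pi:B\to E\times E'$ be dual to the quotient by this subgroup. It is an \'etale isogeny of degree $N^2$, each $\pi^*\cL_P$ is trivial, and $\pi_*\cO_B=\bigoplus_P\cL_P$ (see [Mu], \S\S 7 and 15). The divisor $Y=\pi^*Y_O$ is ample, $Y^2=2N^2$, and
$$H^0(B,\cO(Y))=\bigoplus_PH^0(E\times E',\cO(Y_P)).$$
The summand indexed by $P$ is spanned by a function $G_P$ with divisor $\pi^*Y_P-Y$. For $P\neq O$, its $N$-th power is a constant multiple of $\pi^*(g_P\,g'_{\psi P})$. Identify the formal neighborhoods of the origins by $\pi$. Then $tt'$ is a local equation of $Y$, and $tt'G_P$ is a nonzero constant multiple of $F_P$. This proves the independence. It remains to show that every effective divisor linearly equivalent to $Y$ has multiplicity at most $2N$ at the origin.

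Let $C\subset B$ be an integral curve with multiplicity $m\geq1$ at the origin. We claim that
$$Y\cdot C\geq Nm.$$
As $B$ contains no rational curve, $p_a(C)\geq1+m(m-1)/2$. By adjunction, $C^2=2p_a(C)-2\geq m(m-1)$. If $C^2>0$, it follows that $C^2\geq m^2/2$, and the Hodge index theorem gives
$$(Y\cdot C)^2\geq Y^2\,C^2\geq N^2m^2.$$
If $C^2=0$, then $C$ is an elliptic curve and $m=1$. Since $E$ and $E'$ are not isogenous, $\pi(C)$ is $E\times\{O\}$ or $\{O\}\times E'$. The restriction of $\cL_P$ to either curve is nontrivial for $P\neq O$, so the formula for $\pi_*\cO_B$ shows that $\pi^{-1}(\pi(C))$ is connected. It is also smooth, and hence equal to $C$. Thus $Y\cdot C=N^2$, and the claim holds in this case too.

Summing over components, the multiplicity at the origin of an effective divisor equivalent to $Y$ is at most $Y^2/N=2N$. $\Box$

Order the monomials $t^it'^{i'}$ first by total degree and then by $i$. The {\it initial exponent} of a nonzero series is the pair $(i,i')$ of its first monomial. Let $V$ be the span of the $F_P$, and let $I$ be the set of initial exponents of nonzero elements of $V$. By Proposition \ref{zero}, $I$ has $M$ elements, all with $i+i'\leq2N$. We define
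$$D(t,t')=\det\Big(\mbox{coefficient of }t^it'^{i'}\mbox{ in }F_P\Big)_{(i,i')\in I,\ P\neq O}$$
and we put $A=\sum_Ii$ and $A'=\sum_Ii'$. Note that $A+A'\leq2NM$.

\begin{lemma}\label{invariant}
The set $I$ and the quantity
$$\frac{D(t,t')^{12}}{\Delta(t)^A\,\Delta'(t')^{A'}}$$
do not depend on the parameters $t,t'$, even if these are chosen over an extension field of $K$. This quantity lies in $K^*$.
\end{lemma}

{\bf Proof}: Choose a basis of $V$ whose initial terms are the monomials $t^it'^{i'}$ with $(i,i')\in I$. The matrix of its coefficients at $I$ is unitriangular. So $D(t,t')$ is the determinant of the $F_P$ with respect to this basis, and is not zero. None of this is affected by extension of scalars.

Now change the parameters to $\tilde t=\alpha t+\cdots$ and $\tilde t'=\alpha't'+\cdots$. All the $F_P$ are multiplied by one series with constant term $1$. If we multiply our basis by the same series, its initial terms in the new parameters are $\alpha^{-i}\alpha'^{-i'}\tilde t^i\tilde t'^{i'}$. Hence $I$ is unchanged and $D$ is multiplied by $\alpha^{-A}\alpha'^{-A'}$, which proves the invariance. For the last assertion, take parameters defined over $K$. $\Box$

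\section{The Period Inequality}

\begin{theorem}\label{period}
There is an absolute constant $c_0\geq4$ with the following property. Let $E,E'$ be non-isogenous elliptic curves over $K$, and put $H=\max(h(E),h(E'))$. Let $\psi:E[N]\to E'[N]$ be a group isomorphism, and let $S\subset\Sigma(E)\cap\Sigma(E')$ be a set of places at which $\psi$ is aligned. Then
$$\sum_{v\in S}n_v\log\min(|j|_v,|j'|_v)\leq\frac{300}{N}\,(H+\epsilon c_0\log N).$$
\end{theorem}

{\bf Proof}: Denote the left hand side by $\lambda$. Since $\lambda\leq H$, we may assume that $N>300$. Both sides are unchanged by a finite separable extension of $K$, if $S$ is replaced by the set of places above it. So we may assume that the $N$-torsion is rational and that both curves have good or split multiplicative reduction everywhere. At each $v\in S$ we choose the signs of the uniformizations so that $k_v'\circ\psi=k_v$.

Let $D_v=D(t_v,t_v')$ be the determinant computed with the standard parameters at $v$. By Lemma \ref{invariant}, the product formula and (\ref{disc}), we have
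\begin{equation}\label{lower}
\sum_vn_v\log|D_v|_v\geq-\frac{NM}{6}\,(H+\epsilon c_1).
\end{equation}
On the other hand, expanding the determinant and using Lemma \ref{coeff}, we get
\begin{equation}\label{trivial}
\log|D_v|_v\leq\begin{cases}-6NM\log|N|_v&\mbox{if $v$ is non-archimedean,}\\ c_2NM&\mbox{if $v$ is archimedean.}\end{cases}
\end{equation}

We now improve on this for $v\in S$. We omit $v$ from the absolute value and from the parameters, so that $u=1+t$ and $u'=1+t'$. Let $\cO_v$ be the valuation ring of $K_v$, and put $\rho=\max(|q|,|q'|)$. Because $k'_v\circ\psi=k_v$, the points $-P$ and $-\psi P$ have representatives $w$ and $w'$ such that
$$w^N=q^{Nr},\qquad w'^N=q'^{Nr},$$
with the {\it same} $r\in[0,1)$. We have $|\Theta(w)|=|1-w|\geq|N|$, since either $|w|<1$ or $w$ is a nontrivial $N$-th root of unity. The coefficient of $u^n$ in $\Theta(wu)$ has absolute value
$$|q|^{n(n-1)/2+nr}\leq\rho^{\,|n|(|n|-1)/2},$$
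where in exponents $|n|$ is the ordinary absolute value. The same estimates hold for $E'$.

Put $y=uu'-1=t+t'+tt'$. The equality of the two exponents $r$ allows us to write
$$u^{n+r}u'^{n'+r}=u^{n-n'}(1+y)^{n'+r}=u^{n-n'}\sum_{s\geq0}\binom{n'+r}{s}y^s.$$
We substitute this in the product of the two formulas (\ref{theta}), and collect the terms with a given value $\kappa$ of $n-n'$. We obtain
\begin{equation}\label{expand}
F_P=\sum_{\kappa\in\bZ}\ \sum_{s\geq0}\ b_{\kappa,s}(P)\;UU'u^\kappa y^s,
\end{equation}
where, by (\ref{binom}) and the estimates above,
$$|b_{\kappa,s}(P)|\leq|N|^{-2s-2}\rho^{\,\nu(\kappa)},\qquad \nu(\kappa)=\min_{n-n'=\kappa}\frac{|n|(|n|-1)+|n'|(|n'|-1)}{2}.$$
We always have $\nu(\kappa)\geq0$. For $|\kappa|\geq4$, convexity gives
$$\nu(\kappa)\geq\frac{|\kappa|(|\kappa|-2)}{4}\geq\frac{\kappa^2}{8}.$$
In particular (\ref{expand}) converges coefficient by coefficient.

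The series $UU'u^\kappa y^s$ does not depend on $P$, lies in $\cO_v[[t,t']]$, and vanishes to order $s$ at the origin. Hence each row of $D_v$ is a convergent $\cO_v$-linear combination of the vectors $b_{\kappa,s}=(b_{\kappa,s}(P))_P$ with $s\leq2N$. By multilinearity and the ultrametric inequality, $|D_v|$ is at most the largest absolute value of a determinant formed from $M$ of these vectors with {\it distinct} indices $(\kappa,s)$. The number of indices with $|\kappa|<N/10$ is at most
$$(N/5+1)(2N+1)\leq M/2.$$
So at least $M/2$ of the chosen indices have $\nu(\kappa)\geq N^2/800$. As $4N+2\leq6N$ and $\rho^{-1}=\min(|j|,|j'|)$, we conclude that
\begin{equation}\label{gain}
\log|D_v|_v\leq-6NM\log|N|_v-\frac{MN^2}{1600}\log\min(|j|_v,|j'|_v)\qquad(v\in S).
\end{equation}

Finally we sum over all places, using (\ref{gain}) in $S$ and (\ref{trivial}) elsewhere. The sum of $-n_v\log|N|_v$ over the non-archimedean places is $\epsilon\log N$. Comparing with (\ref{lower}) and dividing by $NM$, we find
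$$\frac{N\lambda}{1600}\leq\frac H6+\epsilon\Big(6\log N+c_2+\frac{c_1}{6}\Big).$$
This proves the theorem. $\Box$

\begin{remark}
Some hypothesis excluding isogenies is needed. If $E=E'$ and $\psi$ is the identity, then $\psi$ is aligned at every place of $\Sigma(E)$, for all $N$. In that case the diagonal lifts to a curve of degree $2$ on $B$, and Proposition \ref{zero} no longer applies.
\end{remark}

\section{Applications}

\subsection{A Bound in Terms of the Szpiro Ratio}

Over a number field, we treat curves of very small height by the isogeny theorem of Masser and W\"ustholz, in the form given in ([GR], Th\'eor\`eme 1.4). It implies that if two abelian surfaces $X,X_1$ are $K$-isogenous, then there is an isogeny $X\to X_1$ of degree at most $(c\,d\max(1,h_F(X)))^\gamma$. Here $d=[K:\bQ]$ and $h_F$ is the stable Faltings height.

Suppose that $E,E'$ are not isogenous, and let $\Gamma$ be the graph of an isomorphism of Galois modules $E[\ell]\to E'[\ell]$. Take $X=E\times E'$ and $X_1=X/\Gamma$. The quotient map embeds $E$ and $E'$ in $X_1$, and their images are its only elliptic subgroups. So every isogeny $X\to X_1$ is an endomorphism of $X$ followed by the quotient map, and has degree at least $\ell^2$. Since $h_F(E)\leq c(1+h(E))$, we get, after adjusting $c$,
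\begin{equation}\label{mw}
\ell\leq\big(c\,d\,(1+\max(h(E),h(E')))\big)^\gamma.
\end{equation}

\begin{theorem}\label{main}
Let $E,E'$ be non-isogenous elliptic curves over $K$, with $h(E)\geq h(E')$ and $\Sigma(E)\neq\emptyset$. Let $\ell$ be a prime, invertible in $K$, such that the Galois modules $E[\ell]$ and $E'[\ell]$ are isomorphic.
\begin{itemize}
\item[(i)] If $K$ is a function field, or if $K$ is a number field and $f(E)\geq c_0\log\ell$, then
$$\ell\leq40000\,\sigma(E)^3.$$
\item[(ii)] If $K$ is a number field of degree $d$, then $\ell\leq(c_3\,d\,\sigma(E))^{c_4}$.
\end{itemize}
\end{theorem}

{\bf Proof}: Write $H=h(E)$, $f=f(E)$ and $\sigma=H/f$, and let $\psi$ be an isomorphism of Galois modules. For (i), we may assume that $\ell>4\sigma$, so that $\ell\geq5$.

We measure a set of places by the sum of its $f_v$. Since $\sum m_vf_v\leq H$, the places with $m_v>4\sigma$ have measure at most $f/4$. The same is true of the places with $m_v'>4\sigma$. The places with $|\ell|_v<1$ have measure at most $\epsilon\log\ell\leq f/4$. If we remove these three sets from $\Sigma(E)$, what remains has measure at least $f/4$.

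Lemma \ref{align} applies at each remaining place, and there we have $1\leq m_v,m_v'\leq4\sigma$. So the pair $(m_v,m_v')$ is constant on a subset $S$ of measure at least $f/(64\sigma^2)$. By the same lemma, a single multiple $b^{-1}\psi$ is aligned at all $v\in S$. For these places
$$n_v\log\min(|j|_v,|j'|_v)=\min(m_v,m_v')f_v\geq f_v.$$
Theorem \ref{period} now gives
$$\frac{f}{64\sigma^2}\leq\frac{300}{\ell}(H+\epsilon c_0\log\ell)\leq\frac{600\,\sigma f}{\ell}.$$
Hence $\ell\leq38400\,\sigma^3$.

For (ii), it remains to consider the case $f<c_0\log\ell$. Then $H<c_0\sigma\log\ell$, and (\ref{mw}) bounds $\ell$ by $(c_5\,d\,\sigma\log\ell)^\gamma$. The assertion follows. $\Box$

\subsection{Function Fields}

\begin{corollary}\label{function}
Let $K$ be the function field of a curve of genus $g$ over an algebraically closed field of characteristic $p\geq0$. Let $E,E'$ be semistable elliptic curves over $K$, at least one of which has nonconstant $j$-invariant. If $E[\ell]\cong E'[\ell]$ as Galois modules for a prime $\ell\neq p$ with
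$$\ell>10^7(2g+1)^3,$$
then $E$ and $E'$ are isogenous.
\end{corollary}

{\bf Proof}: Suppose first that $p>0$ and that $j$ is a nonconstant $p$-th power. Choose $E_1/K$ with invariant $j^{1/p}$. Then $E$ is a quadratic twist of $E_1^{(p)}$, and after twisting $E_1$ we have $E\cong E_1^{(p)}$. The Frobenius isogeny shows that $E_1$ is semistable and that $E_1[\ell]\cong E[\ell]$. Repeating this, we may assume that each of $j,j'$ is either constant or separable.

We may also assume that $h(E)\geq h(E')$. Then $j$ is nonconstant, so $f(E)\geq1$. As $E$ is semistable, $h(E)$ and $f(E)$ are the degrees of its minimal discriminant and of its conductor. Szpiro's inequality, which holds in every characteristic when $j$ is separable (see [PS]), reads
$$h(E)\leq6\,(2g-2+f(E)).$$
Thus $\sigma(E)\leq6(2g+1)$. Since $40000\cdot6^3<10^7$, we conclude by Theorem \ref{main}(i). $\Box$

By extension of constants, the corollary applies in particular to function fields over finite fields.

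\subsection{Elliptic Curves over $\bQ$}

\begin{corollary}
Assume the $abc$ conjecture, and let $T$ be a finite set of primes. There is a constant $\ell_T$ such that any two elliptic curves over $\bQ$ which are semistable outside $T$, and have isomorphic $\ell$-torsion Galois modules for some prime $\ell>\ell_T$, are isogenous. If $T$ is empty, they are isogenous over $\bQ$.
\end{corollary}

{\bf Proof}: Suppose that the curves are not isogenous and that $h(E)\geq h(E')$. The $abc$ conjecture implies the strong form of Szpiro's conjecture (see [Oe]), and hence $h(E)\leq7\log{\rm cond}(E)+O(1)$. The exponents in the conductor are at most $8$, so
$$h(E)\leq7f(E)+C_T$$
for a constant $C_T$. If $f(E)=0$, then (\ref{mw}) bounds $\ell$. Otherwise $f(E)\geq\log2$, so $\sigma(E)\leq7+C_T/\log2$, and Theorem \ref{main}(ii) bounds $\ell$.

Now let $E,E'$ be isogenous and semistable everywhere. Then $E$ has a prime of multiplicative reduction, and so has no complex multiplication. Hence $E'$ is $\bQ$-isogenous to a twist of $E$ by a character of order at most two. Inertia acts unipotently on the Tate modules of both curves, so this character is unramified at every prime, and is trivial. $\Box$

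For the last application, we order the curves $y^2=x^3+ax+b$, with $a,b\in\bZ$, by $\max(|a|^3,b^2)$. Much sharper results on the typical size of the Szpiro ratio are known [FNT], but a simple count is enough for us.

\begin{corollary}
The set ${\cal E}$ of elliptic curves over $\bQ$ with $\Sigma(E)\neq\emptyset$ and $\sigma(E)\leq13$ has density one. There is an absolute constant $\ell_0$ such that if $E\in{\cal E}$, if $E'/\bQ$ is any elliptic curve with $h(E')\leq h(E)$, and if $E[\ell]\cong E'[\ell]$ for a prime $\ell>\ell_0$, then $E$ and $E'$ are isogenous. In particular, the Frey--Mazur conjecture holds for all pairs of curves in ${\cal E}$.
\end{corollary}

{\bf Proof}: By Theorem \ref{main}(ii), only the density needs proof. There are about $4X^5$ pairs $(a,b)$ with $|a|\leq X^2$ and $|b|\leq X^3$. Put $n=4a^3+27b^2$, so that $|n|\leq31X^6$. For every $\eta>0$, the number of integers in this range with a given radical is $O_\eta(X^\eta)$. Since $n$ and $a$ determine $b$ up to sign, only $O(X^4)$ pairs have $n=0$ or ${\rm rad}(n)\leq X$. Moreover, only $O(X^{9/2})$ pairs have $\gcd(a,b)>X^{1/2}$.

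Consider any other pair. We have $j=6912a^3/n$, and every prime which divides $n$ but not $6\gcd(a,b)$ lies in $\Sigma(E)$. Therefore
$$f(E)\geq\tfrac12\log X-\log6,\qquad h(E)\leq6\log X+O(1),$$
and $\sigma(E)\leq13$ when $X$ is large. $\Box$

\begin{remark}
\begin{itemize}
\item[(i)] Semistability is used only to bound $\sigma(E)$, and Theorem \ref{main} allows any reduction. In general, however, Szpiro's inequality also counts the additive places with potentially good reduction, and we have no analogue of (\ref{gain}) at those places.
\item[(ii)] In characteristic zero, the theorem of [BT] needs no semistability and depends only on the gonality. There Corollary \ref{function} adds only an algebraic proof and an explicit bound.
\end{itemize}
\end{remark}

\vspace{.2in}
\centerline{\bf References}

\begin{itemize}
\item[{\bf [Ba]}] Th. Bauer, Seshadri constants and periods of polarized abelian varieties (with an appendix by Th. Bauer and T. Szemberg), Math. Ann. 312 (1998) 607-623.

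\item[{\bf [Be]}] D. Bertrand, S\'eries d'Eisenstein et transcendance, Bull. Soc. Math. France 104 (1976) 309-321.

\item[{\bf [BT]}] B. Bakker and J. Tsimerman, $p$-torsion monodromy representations of elliptic curves over geometric function fields, Ann. of Math. 184 (2016) 709-744.

\item[{\bf [Da]}] H. Darmon, Serre's conjectures, in {\it Seminar on Fermat's Last Theorem}, CMS Conf. Proc. 17 (1995) 135-153.

\item[{\bf [FNT]}] \'E. Fouvry, M. Nair and G. Tenenbaum, L'ensemble exceptionnel dans la conjecture de Szpiro, Bull. Soc. Math. France 120 (1992) 485-506.

\item[{\bf [Fr]}] G. Frey, On ternary equations of Fermat type and relations with elliptic curves, in {\it Modular Forms and Fermat's Last Theorem}, Springer, 1997, 527-548.

\item[{\bf [GR]}] \'E. Gaudron and G. R\'emond, Polarisations et isog\'enies, Duke Math. J. 163 (2014) 2057-2108.

\item[{\bf [HS]}] M. Hindry and J. Silverman, The canonical height and integral points on elliptic curves, Invent. Math. 93 (1988) 419-450.

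\item[{\bf [KO]}] A. Kraus and J. Oesterl\'e, Sur une question de B. Mazur, Math. Ann. 293 (1992) 259-275.

\item[{\bf [La]}] M. Laurent, Sur quelques r\'esultats r\'ecents de transcendance, Ast\'erisque 198-200 (1991) 209-230.

\item[{\bf [Ma]}] B. Mazur, Rational isogenies of prime degree, Invent. Math. 44 (1978) 129-162.

\item[{\bf [Mu]}] D. Mumford, {\it Abelian Varieties}, Oxford University Press, 1970.

\item[{\bf [MW1]}] D. Masser and G. W\"ustholz, Periods and minimal abelian subvarieties, Ann. of Math. 137 (1993) 407-458.

\item[{\bf [MW2]}] D. Masser and G. W\"ustholz, Galois properties of division fields of elliptic curves, Bull. London Math. Soc. 25 (1993) 247-254.

\item[{\bf [Oe]}] J. Oesterl\'e, Nouvelles approches du ``th\'eor\`eme'' de Fermat, S\'eminaire Bourbaki, Ast\'erisque 161-162 (1988) 165-186.

\item[{\bf [PS]}] J. Pesenti and L. Szpiro, In\'egalit\'e du discriminant pour les pinceaux elliptiques \`a r\'eductions quelconques, Compositio Math. 120 (2000) 83-117.

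\item[{\bf [ST]}] J.-P. Serre and J. Tate, Good reduction of abelian varieties, Ann. of Math. 88 (1968) 492-517.

\item[{\bf [Ta]}] J. Tate, A review of non-Archimedean elliptic functions, in {\it Elliptic Curves, Modular Forms and Fermat's Last Theorem}, International Press, 1995, 162-184.
\end{itemize}

\end{document}
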